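\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\dx}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem*{Corollary}{Corollary}
\allowdisplaybreaks

\begin{document}

\title{On sums of a square, a cube and a fourth power of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k=3$ or $4$. We prove that almost all integers satisfying the necessary
congruence conditions are of the form $p_1^2+p_2^3+p_3^k$ with $p_1,p_2,p_3$
prime. Hence every large even integer equals $p_1+p_2^2+p_3^3+p_4^4$. We also
solve Diophantine inequalities in four primes with exponents $(1,2,3,k)$ for
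real $1<k\le4$, and with exponents $(2,2,2,k)$ for real $1<k<2$. The main
step is to show that the exponential sum over squares of primes obeys Weyl's
inequality in full strength, outside a set which carries a negligible part of
its fourth moment.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we settle two of the three remaining cases of the ternary
``almost all'' problem for mixed powers of primes. We call an odd integer $n$
\emph{$3$-admissible} if $n\not\equiv5\pmod 7$, and \emph{$4$-admissible} if
$n\not\equiv2\pmod 3$. The letter $p$ always denotes a prime.

\begin{Theorem}\label{T1}
Let $k\in\{3,4\}$ and $A>0$. All $k$-admissible integers $n\le N$, with
$O_A(N(\log N)^{-A})$ exceptions, can be written as
\[
  n=p_1^2+p_2^3+p_3^k.
\]
\end{Theorem}

\begin{Corollary}
Let $k\in\{3,4\}$. Every sufficiently large even integer can be written in
each of the forms
\[
  p_1+p_2^2+p_3^3+p_4^k
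  \qquad\text{and}\qquad
  p_1^2+p_2^2+p_3^3+p_4^3+p_5^4+p_6^4.
\]
\end{Corollary}

The method also applies to real coefficients and real exponents.

\begin{Theorem}\label{T2}
There is an absolute constant $c>0$ with the following property. Let
$(k_1,k_2,k_3,k_4)$ be either
\[
  \text{\rm(i)}\ \ (1,2,3,k)\ \text{ with } 1<k\le4,
  \qquad\text{or}\qquad
  \text{\rm(ii)}\ \ (2,2,2,k)\ \text{ with } 1<k<2.
\]
Suppose that both signs occur among the non-zero real numbers
$\lambda_1,\dots,\lambda_4$, and that $\lambda_1/\lambda_2\notin\mathbb{Q}$.
Then, for every $\varpi\in\R$, infinitely many quadruples of primes satisfy
\[
  \bigl|\lambda_1p_1^{k_1}+\dots+\lambda_4p_4^{k_4}+\varpi\bigr|
  \le\exp\bigl(-(\log\max_jp_j)^{c}\bigr).
\]
\end{Theorem}

The triples of integers $2\le k_1\le k_2\le k_3$ with $\sum1/k_j>1$ are
$(2,2,k)$, $(2,3,3)$, $(2,3,4)$ and $(2,3,5)$. Hua \cite{Hua38} proved the
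analogue of Theorem~\ref{T1} for $(2,2,k)$ in 1938. With integer variables,
the other three cases are due to Davenport and Heilbronn \cite{DH}, Roth
\cite{Roth} and Vaughan \cite{V80} respectively. Br\"udern and Kawada
\cite{BK} treated them with two primes and one almost prime. For ascending
powers of primes, Prachar \cite{Pr} showed in 1953 that almost all even
integers are of the form $p_1^2+p_2^3+p_3^4+p_4^5$, and that all large odd
integers are of the form $p_1+p_2^2+p_3^3+p_4^4+p_5^5$. We remove the fifth
power from both statements. The first one can not be shortened further, since
$p_1^2+p_2^3$ takes only $O(N^{5/6})$ values up to $N$. The case $(2,3,5)$
remains open: see \S\ref{sec:remark}.

Our starting point was the work of Languasco and Zaccagnini \cite{LZ} on the
form $\lambda_1p_1+\lambda_2p_2^2+\lambda_3p_3^k$ with $1<k<33/29$. Gambini
\cite{Gam} replaced the linear prime by two prime squares, which leaves
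$\sum1/k_j$ unchanged, and obtained the range $1<k<7/6$. For his problem,
Theorem~\ref{T2}(ii) covers the whole range $\sum1/k_j>2$ above the
square-root barrier of the circle method. Those papers approximate to within a
negative power of $\max p_j$, which we do not, and we make no new claim about
the ternary inequality of \cite{LZ}.

The difficulty in all these problems is that the known mean values are as
large as the main term, and no variable is left over to supply a pointwise
saving. With an integer square one can use the square-root cancellation in
Weyl's inequality instead, but this is unknown for primes. Theorems~\ref{T3}
and \ref{T4} in \S\ref{sec:L4} provide a substitute.

They rest on an idea from the recent solution of the problem of four prime
squares by Green and Peluse \cite{GP}, and by Ding, Li, Liu, Sun and Zhao
\cite{D1}; see also Green and Sawhney \cite{GS} and, for eight cubes,
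\cite{D2}. A multiple of a modulus with many prime factors has many
representations by a binary quadratic form, and an average over these is
controlled by the Gowers $U^3$-norm. Our Lemma~\ref{L:vN} adapts
Proposition~1.2 of \cite{GP} to the form $x^2-y^2$. Those papers find a
binary quadratic form inside the equation, whereas Theorem~\ref{T1} contains
a single square. The new step is Lemma~\ref{L:amp}, which turns the idea into
a bound for the large values of one exponential sum.

\section{Proof of Theorem \ref{T1}}

Let $X$ be large and $L=\log X$. We write $e(t)=e^{2\pi it}$, $\tau$ for the
divisor function and $\|t\|$ for the distance from $t$ to $\Z$. The constant
$C$ and the arbitrarily small $\eps>0$ may change from line to line. Implicit
constants may depend on $\eps$, $A$, $k$, $\varpi$ and the real coefficients,
while $C$ depends at most on $k$. The letter $I$ denotes any interval of
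length $1$, and all bounds are uniform in $I$. For $k\ge1$ put
\[
  S_k(\alpha)=\sum_{p^k\le X}\log p\ e(p^k\alpha),
  \qquad
  T_k(\alpha)=\int_0^{X^{1/k}}e(t^k\alpha)\dx t,
\]
so that
\begin{equation}\label{Tbound}
  T_k(\alpha)\ll X^{1/k}(1+X|\alpha|)^{-1/k}.
\end{equation}

Let $k\in\{3,4\}$, $\rho=5/6+1/k>1$ and $B=L^b$, where $b$ is large in terms
of $A$. Let $\M\subset\R/\Z$ be the union of the arcs $|\alpha-a/q|\le B/X$
with $q\le B$ and $(a,q)=1$, and let $\m$ be its complement. For
$X/2<n\le X$ set
\[
  \mathcal{R}(n,\mathfrak{X})
  =\int_{\mathfrak{X}}S_2(\alpha)S_3(\alpha)S_k(\alpha)e(-n\alpha)\dx\alpha.
\]
By dyadic summation, it is enough to prove that
$\mathcal{R}(n,\M)+\mathcal{R}(n,\m)>0$ for all but $O(XL^{-A})$ admissible
$n$ in this range.

\subsection{The major arcs}

A star on a sum restricts it to reduced residues modulo $q$. Put
\[
  G_j(q,a)=\sideset{}{^*}\sum_{x}e(ax^j/q),
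  \qquad
  \mathfrak{a}(q,n)=\sideset{}{^*}\sum_{a}
  \frac{G_2(q,a)G_3(q,a)G_k(q,a)}{\varphi(q)^3}\,e(-an/q).
\]
On $\M$, the Siegel--Walfisz theorem gives
\[
  S_j(a/q+\beta)=\varphi(q)^{-1}G_j(q,a)T_j(\beta)
  +O\bigl(X^{1/j}\exp(-L^{1/3})\bigr).
\]
By \eqref{Tbound}, extending the integral of $T_2T_3T_k(\beta)e(-n\beta)$
from $|\beta|\le B/X$ to $\R$ costs $O(X^{\rho-1}B^{1-\rho})$. By Fourier
inversion the complete integral is $\gamma_kn^{\rho-1}$, where
$\gamma_k=\Gamma(3/2)\Gamma(4/3)\Gamma(1+1/k)/\Gamma(\rho)$. Hence
\begin{equation}\label{major}
  \mathcal{R}(n,\M)=(\gamma_k+o(1))\,\mathfrak{S}(n)\,n^{\rho-1}
  +O(X^{\rho-1}L^{-1}),
  \qquad
  \mathfrak{S}(n)=\sum_{q\le B}\mathfrak{a}(q,n).
\end{equation}

\subsection{Lower bound for $\mathfrak{S}(n)$}

The function $\mathfrak{a}(q,n)$ is multiplicative in $q$. It is supported on
squarefree $q$, because for $t\ge2$ we have $G_3(2^t,a)=0$, and
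$G_2(p^t,a)=0$ if $p$ is odd. Furthermore
$G_j(p,a)=\sum_{\chi^j=\chi_0}\bar\chi(a)g(\chi)$, where the Gauss sum
$g(\chi)$ is $-1$ for $\chi=\chi_0$ and has modulus $p^{1/2}$ otherwise. In
particular, $G_j(q,a)\ll q^{1/2+\eps}$ for squarefree $q$. Also,
$(p-1)^3\mathfrak{a}(p,n)$ is a sum of at most $24$ terms
\[
  g(\chi_1)g(\chi_2)g(\chi_3)
  \sideset{}{^*}\sum_a\overline{\chi_1\chi_2\chi_3}(a)e(-an/p),
  \qquad \chi_1^2=\chi_2^3=\chi_3^k=\chi_0.
\]
If no $\chi_i$ is principal then, since $k\in\{3,4\}$, neither is their
product. So every term has modulus at most $p^2$, and
$\mathfrak{a}(p,n)\ll1/p$ uniformly in $n$.

Next, $1+\mathfrak{a}(p,n)$ is $p(p-1)^{-3}$ times the number of solutions of
$x^2+y^3+z^k\equiv n\pmod p$ in units. For admissible $n$ there is always a
solution. For $p=2,3,7$, inspection shows that solubility is equivalent to
admissibility. For $p\ge5$ with $p\equiv2\pmod3$, every unit is a cube and
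$x^2$ takes at least two values. For $p=13$, the sum $y^3+z^k$ takes nine
values and $n-x^2$ takes six. For $p\ge19$ with $p\equiv1\pmod3$ we use the
Cauchy--Davenport theorem, noting that
$(p-1)\bigl(\frac56+\frac1{(k,p-1)}\bigr)-2\ge p$. It follows that
\[
  \Pi(n):=\prod_{p\le B}(1+\mathfrak{a}(p,n))\gg(\log L)^{-C}
\]
for all admissible $n$.

The difference $\Pi(n)-\mathfrak{S}(n)$ is the sum of $\mathfrak{a}(q,n)$
over the divisors $q>B$ of $\prod_{p\le B}p$. By Rankin's trick, the terms
with $q>X^{1/2}$ contribute at most
$X^{-1/(2\log B)}\prod_{p\le B}(1+C/p)\ll L^{-1}$. By the dual large sieve
inequality, the sum $\Sigma(n)$ of the other terms satisfies
\[
  \sum_{n\le X}|\Sigma(n)|^2\ll X\sum_{q>B}q\cdot q^{-3+\eps}\ll XB^{-1/2}.
\]
Thus, for all but $O(XL^2B^{-1/2})$ admissible $n\le X$,
\begin{equation}\label{series}
  \mathfrak{S}(n)=\Pi(n)+O(L^{-1})\gg(\log L)^{-C}.
\end{equation}

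\subsection{The minor arcs}

We allow real coefficients and exponents here, for use in \S\ref{sec:dioph}.
Define the \emph{height} of $\alpha\in\R$ by
\[
  H(\alpha)=\min_{q\ge1}\,(q+X\|q\alpha\|).
\]
If $q$ is the least minimizer and $a$ is a nearest integer to $q\alpha$, we
say that $a/q$ is \emph{attached} to $\alpha$. Then $(a,q)=1$ and
$H(\alpha)=q(1+X|\alpha-a/q|)$. Dirichlet's theorem shows that
$H=H(\alpha)\le2X^{1/2}$. Applied with parameter $2X/H$, it also yields a
reduced fraction $a'/r$ with $r\le 2X/H$ and $|r\alpha-a'|<H/(2X)$. By the
definition of $H$,
\begin{equation}\label{dirichlet}
  |\alpha-a'/r|<r^{-2},\qquad H/2\le r\le2X/H.
\end{equation}
With this fraction, the inequalities of Weyl and Vinogradov (Lemma~2.4 and
Theorem~3.1 of \cite{Vbook}) give
\begin{gather}
  \sum_{x\le y}e(\alpha x^2+\gamma x)\ll X^{1/2+\eps}H(\alpha)^{-1/2}
  \qquad(y\le X^{1/2},\ \gamma\in\R),\label{weyl}\\
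  S_1(\alpha)\ll\bigl(XH(\alpha)^{-1/2}+X^{4/5}\bigr)L^4.\label{vino}
\end{gather}
Theorem~\ref{T4} below provides an absolute constant $c_0\in(0,1/30)$ and a
measurable set $\E$ of period $1$ such that
\begin{equation}\label{key}
  \int_{\E\cap I}|S_2(\alpha)|^4\dx\alpha\ll X\exp(-L^{c_0}),
  \qquad
  |S_2(\alpha)|^2\ll\frac{X^{1+\eps}}{H(\alpha)}\quad(\alpha\notin\E).
\end{equation}

We shall use Hua's lemma with logarithmic losses (Theorem~4 of
\cite{Huabook}): for integers $1\le j\le k$ and $Y\ge2$,
\begin{equation}\label{hua}
  \int_0^1\Bigl|\sum_{x\le Y}e(\alpha x^k)\Bigr|^{2^j}\dx\alpha
  \ll Y^{2^j-j}(\log Y)^C.
\end{equation}
By orthogonality the same bound holds for $S_k$, with $Y=X^{1/k}$.

We also need two consequences of the positivity of Fej\'er's kernel. The
function $K_\eta(\alpha)=(\sin(\pi\eta\alpha)/\pi\alpha)^2$ has Fourier
transform $\max(0,\eta-|t|)$. Integrating against a translate of $K_1$, we
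see that a non-negative finite sum $G(\alpha)=\sum_jc_je(\xi_j\alpha)$ with
real $\xi_j$ satisfies
\begin{equation}\label{fejer1}
  \int_IG(\alpha)\dx\alpha\ll\sum_{|\xi_j|<1}|c_j|.
\end{equation}
Moreover, if $0<\gamma\le1$ and $M=\lceil1/(4\gamma)\rceil$, then
\begin{equation}\label{fejer2}
  \mathbf{1}_{\|t\|\le\gamma}\ll\gamma\sum_{|h|<M}(1-|h|/M)e(ht).
\end{equation}

From now on $\sigma=10^{-3}$.

\begin{Lemma}[Harman \cite{Har}, Ren \cite{Ren}]\label{L:point}
Let $k\in\{2,3,4\}$ and let $a/q$ be attached to $\alpha$. If
$|S_k(\alpha)|>X^{1/k-\sigma}$, then $H(\alpha)\le X^{5\sigma}$ and
\[
  S_k(\alpha)\ll
  \frac{X^{1/k}L^C\tau(q)^C}{q^{1/2}(1+X|\alpha-a/q|)^{1/k}}.
\]
In particular, $S_2(\alpha)\ll X^{1/2}L^CH(\alpha)^{-2/5}+X^{1/2-\sigma}$ for
every $\alpha$.
\end{Lemma}

\begin{proof}
Let $Y=X^{1/k}$. With $r$ as in \eqref{dirichlet}, Harman's estimate is
\[
  S_k(\alpha)\ll Y^{1+\eps}(r^{-1}+Y^{-1/2}+rX^{-1})^{4^{1-k}}.
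\]
If $H(\alpha)\ge Y^{1/2}$, this is $O(YX^{-1/512+\eps})$, against the
hypothesis. So $H(\alpha)<Y^{1/2}$. Ren's estimate, with
$h=q(1+x^k|\alpha-a/q|)$, is
\[
  \sum_{x<m\le2x}\Lambda(m)e(m^k\alpha)
  \ll\tau(q)^C(\log x)^C\bigl(x^{1/2}h^{1/2}+x^{4/5}+xh^{-1/2}\bigr).
\]
For $x\le Y$ the first two terms in the bracket are $O(Y^{4/5})$, and the
third is at most $Yq^{-1/2}(1+X|\alpha-a/q|)^{-1/k}$. Dyadic summation gives
the stated bound. It implies $X^{-\sigma}\ll X^\eps H(\alpha)^{-1/4}$, whence
$H(\alpha)\le X^{5\sigma}$.
\end{proof}

The saving in \eqref{key} is less than a power of $X$. We must therefore
avoid the usual factor $X^\eps$ in the next mean value.

\begin{Lemma}\label{L:div}
Let $\lambda\mu\ne0$. If $s=1$ and $1<k<2$, or if $s=2$ and $1<k\le4$, then
\[
  \int_I|S_2(\lambda\alpha)|^2|S_k(\mu\alpha)|^{2s}\dx\alpha\ll X^{2s/k}L^C.
\]
\end{Lemma}

\begin{proof}
After rescaling we may take $\lambda=1$. Put $Y=X^{1/k}$,
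$D(\mathbf{z})=\sum_{j\le s}(z_j^k-z_{s+j}^k)$ and
$w(\mathbf{p})=\prod_{j\le2s}\log p_j$. By \eqref{fejer1} the integral is
\[
  \ll L^2\sum_{p_1,\dots,p_{2s}\le Y}w(\mathbf{p})\,
  \#\{1\le x,y\le X^{1/2}:|x^2-y^2+\mu D(\mathbf{p})|<1\}.
\]
The terms with $x=y$ give $O(Y^{k/2}N_0L^C)$, where $N_0$ counts the integer
vectors $\mathbf{z}\in[1,Y]^{2s}$ with $|\mu D(\mathbf{z})|<1$. If $s=1$ then
$N_0\ll Y$. If $s=2$ and $k=4$, then $N_0\ll Y^2L^C$ by \eqref{hua}. If $s=2$
and $k<4$, we use Theorem~2 of Robert and Sargos \cite{RS}: the inequality
$|D(\mathbf{z})|\le\delta Z^k$ has $O(Z^{2+\eps}+\delta Z^{4+\eps})$
solutions in $(Z,2Z]^4$. By dyadic decomposition and H\"older's inequality,
$N_0\ll Y^{\eps}(Y^2+Y^{4-k})$. In every case $Y^{k/2}N_0\ll Y^{2s}L^C$.

An integer $m\ne0$ equals $x^2-y^2$ in at most $\tau(|m|)$ ways. By van der
Corput's inequality (see Landreau \cite{Lan}), for fixed $\delta>0$ and
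$1\le m\le X$ we have
$\tau(m)\ll\sum_{d\mid m,\,d\le X^\delta}\tau(d)^{C(\delta)}$. If $d\mid m$
and $|m+\mu D(\mathbf{p})|<1$, then $\|\mu D(\mathbf{p})/d\|\le1/d$. Since
$\sum_{d\le X}\tau(d)^C/d$ is bounded by a power of $L$, it suffices to find
$\delta=\delta(k)>0$ such that
\begin{equation}\label{level}
  \sum_{\|\mu D(\mathbf{p})/d\|\le1/d}w(\mathbf{p})\ll\frac{Y^{2s}L^C}{d}
  \qquad(d\le X^\delta).
\end{equation}

Suppose that $k$ is not an integer, and let $U(t)=\sum_{z\le Y}e(tz^k)$. We
replace primes by integers and use \eqref{fejer2}. The left side of
\eqref{level} is then $\ll L^{2s}d^{-1}\sum_{|h|<d}|U(\mu h/d)|^{2s}$. By van
der Corput's derivative estimates (Theorem~2.9 of \cite{GK}) there is
$\delta_1(k)>0$ such that $U(t)\ll Y^{1-\delta_1}$ for
$Y^{(1-k)/2}\le|t|\ll1$. For small $\delta$ the term $h=0$ dominates, and
\eqref{level} follows.

Suppose that $k$ is an integer, so that $s=2$, and take $\delta=\sigma$. By
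\eqref{fejer2} it is enough to show that
$\sum_{|h|<d}|S_k(\mu h/d)|^4\ll Y^4L^C$. The terms with
$|S_k(\mu h/d)|\le YX^{-\sigma}$ contribute $O(Y^4)$. For the others,
Lemma~\ref{L:point} shows that $\mu h/d$ lies within $X^{5\sigma-1}$ of its
attached fraction $a/q$. So these fractions are distinct and bounded, and the
same lemma bounds the contribution by
$O(Y^4L^C\sum_{q\le X}\tau(q)^C/q)$.
\end{proof}

The following is a version of Br\"udern's pruning lemma \cite{Bru} with real
frequencies.

\begin{Lemma}\label{L:prune}
For $\mu\ne0$ and $1\le Z\le X^{1/2}$ we have
\[
  \int_{\alpha\in I,\ H(\alpha)\le Z}|S_3(\mu\alpha)|^2\dx\alpha
  \ll ZX^{\eps-1}(ZX^{1/3}+X^{2/3}).
\]
\end{Lemma}

\begin{proof}
If $H(\alpha)\le Z$, then $\|q\alpha\|\le Z/X$ for some $q\le Z$. By
\eqref{fejer2} and \eqref{fejer1}, the integral is at most $O(L^2Z/X)$ times
the number of solutions of
\[
  |qh+\mu(p_1^3-p_2^3)|<1,\qquad
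  q\le Z,\quad|h|\le X/Z,\quad p_1,p_2\le X^{1/3}.
\]
There are $O(ZX^{1/3})$ solutions with $h=0$. By the divisor bound there are
$O(X^{2/3+\eps})$ others.
\end{proof}

\begin{Lemma}\label{L:minor}
Let $\lambda\mu\nu\ne0$, $1<k\le4$ and $1\le\Delta\le\exp(L^{c_0})$. Let $\n$
be the set of $\alpha\in I$ with $|S_2(\lambda\alpha)|\le2X^{1/2}/\Delta$.
Then
\[
  \int_\n|S_2(\lambda\alpha)S_3(\mu\alpha)S_k(\nu\alpha)|^2\dx\alpha
  \ll X^{2/3+2/k}L^C\Delta^{-1/4}.
\]
\end{Lemma}

\begin{proof}
We may again take $\lambda=1$. By Cauchy's inequality and Lemma~\ref{L:div},
it suffices to prove that
\begin{equation}\label{233}
  \int_\n|S_2(\alpha)|^2|S_3(\mu\alpha)|^4\dx\alpha\ll X^{4/3}L^C\Delta^{-1/2}.
\end{equation}
By \eqref{key} and \eqref{hua}, the set $\n\cap\E$ contributes at most
\[
  \Bigl(\int_{\E\cap I}|S_2(\alpha)|^4\dx\alpha\Bigr)^{1/2}
  \Bigl(\int_I|S_3(\mu\alpha)|^8\dx\alpha\Bigr)^{1/2}
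  \ll(X/\Delta)^{1/2}X^{5/6}L^C.
\]

Next let $\n_1$ be the part of $\n$ where $|S_3(\mu\alpha)|>X^{1/3-\sigma}$.
Lemma~\ref{L:point} gives
\[
  \int_{\n_1}|S_3(\mu\alpha)|^6\dx\alpha
  \ll X^2L^C\sum_{q\ge1}\frac{\tau(q)^C}{q^2}
  \int_\R\frac{\dx\beta}{(1+X|\beta|)^2}\ll XL^C,
\]
while $\int_\n|S_2|^6\ll X^2L^C\Delta^{-2}$ by \eqref{hua}. By H\"older's
inequality, $\n_1$ contributes $O(X^{4/3}L^C\Delta^{-2/3})$.

On the rest of $\n$ we have $|S_2(\alpha)|^2\ll X^{1+\eps}/H(\alpha)$ and
$|S_3(\mu\alpha)|\le X^{1/3-\sigma}$. The points with
$H(\alpha)>X^{1/3+\sigma}$ contribute
\[
  \ll X^{2/3-\sigma+\eps}\int_I|S_3(\mu\alpha)|^4\dx\alpha
  \ll X^{4/3-\sigma+\eps}.
\]
For $1\le Z\le X^{1/3+\sigma}$, Lemma~\ref{L:prune} shows that the points
with $Z/2<H(\alpha)\le Z$ contribute
\[
  \ll\frac{X^{1+\eps}}{Z}\cdot X^{2/3-2\sigma}\cdot ZX^{-1}X^{2/3+\sigma}
  = X^{4/3-\sigma+\eps}.
\]
Summing over $O(L)$ values of $Z$, we obtain \eqref{233}.
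\end{proof}

\subsection{Completion of the proof}

On $\m$ we have $H(\alpha)>B$, so $|S_2(\alpha)|\le X^{1/2}B^{-1/3}$ by
Lemma~\ref{L:point}, if $b$ is large. Bessel's inequality and
Lemma~\ref{L:minor} give
\[
  \sum_n|\mathcal{R}(n,\m)|^2\ll X^{2\rho-1}L^CB^{-1/12}.
\]
For large $b$, therefore, $|\mathcal{R}(n,\m)|\le X^{\rho-1}L^{-1}$ for all
but $O(XL^{-A})$ values of $n$. Together with \eqref{major} and
\eqref{series}, this proves Theorem~\ref{T1}.

For the Corollary, let $n$ be large and even. There is a reduced class modulo
$42$ such that $n-p$ is $k$-admissible for all $p$ in it. This class contains
$\gg n/\log n$ primes $p<n$, so Theorem~\ref{T1} with $A=2$ applies to some
$n-p$. Likewise there are $\gg n$ positive integers $m<n$ such that $m$ and
$n-m$ are both $4$-admissible, and for almost all of them neither number is
exceptional. \qed

\subsection{Remark on the range of $k$}\label{sec:remark}

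The restriction $k\le4$ enters the minor arcs only through Lemma~\ref{L:div}.
That lemma is false for $k=5$ and $\lambda=\mu=1$, since the diagonal
solutions alone contribute $\gg X^{9/10}$. The triple $(2,3,5)$ thus needs a
further idea.

\section{Proof of Theorem \ref{T2}}\label{sec:dioph}

We use the Davenport--Heilbronn method, set up as in \cite{LZ}. Let
$\theta=\lambda_1/\lambda_2$ and $X=q_0^2$, where $q_0$ runs over the large
denominators of the convergents to $\theta$. Then
\begin{equation}\label{best}
  \|\theta m\|\ge1/(2q_0)\qquad(0<|m|<q_0).
\end{equation}
In this section we put
\[
  \rho=\sum_{j=1}^4\frac1{k_j},\quad
  \Delta=\exp(L^{c_0}),\quad B=\Delta^4,\quad\eta=\Delta^{-1/9},\quad
  \mathcal{S}(\alpha)=\prod_{j=1}^4S_{k_j}(\lambda_j\alpha).
\]
Let $\mathcal{N}(X)$ count the quadruples with $p_j^{k_j}\le X$ and
$|\sum_j\lambda_jp_j^{k_j}+\varpi|<\eta$. We shall prove the second
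inequality in
\begin{equation}\label{goal}
  \eta L^4\mathcal{N}(X)\ge
  \int_\R\mathcal{S}(\alpha)K_\eta(\alpha)e(\varpi\alpha)\dx\alpha
  \gg\eta^2X^{\rho-1};
\end{equation}
the first is immediate. Then $\mathcal{N}(X)\to\infty$, and Theorem~\ref{T2}
follows with $c=c_0/2$. The major arc is $|\alpha|\le B/X$, the intermediate
arc $\m$ is $B/X<|\alpha|\le\Delta$, and the trivial arc is
$|\alpha|>\Delta$. Note that $K_\eta(\alpha)\le\min(\eta^2,\alpha^{-2})$.

\subsection{The major arc}

Here the Prime Number Theorem gives
$S_{k_j}(\lambda_j\alpha)=T_{k_j}(\lambda_j\alpha)+O(X^{1/k_j}\exp(-L^{1/3}))$.
We insert this and extend the integral to $\R$ by \eqref{Tbound}. Up to an
error $o(\eta^2X^{\rho-1})$, the contribution is
\[
  \int_{[0,X]^4}\max\Bigl(0,\eta-\Bigl|\sum_j\lambda_ju_j+\varpi\Bigr|\Bigr)
  \prod_j\frac{u_j^{1/k_j-1}}{k_j}\dx\mathbf{u}.
\]
The product is $\gg X^{\rho-4}$. By the hypothesis on the signs, the
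hyperplane $\sum\lambda_ju_j=0$ meets the interior of the cube. So the
integral is $\gg X^{\rho-4}\eta^2X^3=\eta^2X^{\rho-1}$.

\subsection{The intermediate arc}

We claim that
\begin{equation}\label{inter}
  \int_{I\cap\m}|\mathcal{S}(\alpha)|\dx\alpha\ll X^{\rho-1}L^C\Delta^{-1/8}.
\end{equation}
Since $\sum_{j\in\Z}\sup_{[j,j+1]}K_\eta\ll\eta$, this implies that $\m$
contributes $o(\eta^2X^{\rho-1})$ to \eqref{goal}.

For $\alpha\in\m$ and $i=1,2$, let $H_i=H(\lambda_i\alpha)$ and let $a_i/q_i$
be attached to $\lambda_i\alpha$. We have $q_i\le H_i$ and
$|q_i\lambda_i\alpha-a_i|\le H_i/X$. Hence $m=q_1a_2$ satisfies
\begin{equation}\label{mrel}
  |m|\ll\Delta q_1q_2,\qquad|\theta m-q_2a_1|\ll H_1H_2/X.
\end{equation}
If $a_2=0$, then $q_2=1$ and $H_2=1+X|\lambda_2\alpha|\gg B$. If $a_2\ne0$,
then either $|m|\ge q_0$ or \eqref{best} applies, and in both cases
\begin{equation}\label{HH}
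  H_1H_2\gg X^{1/2}/\Delta.
\end{equation}

\smallskip\noindent\textbf{Case (i).}
Where $|S_2(\lambda_2\alpha)|\le2X^{1/2}/\Delta$, the bound \eqref{inter}
follows from Cauchy's inequality, Lemma~\ref{L:minor} and
$\int_0^1|S_1|^2\ll XL$. By \eqref{hua}, the rest of $I\cap\m$ has measure
$O(\Delta^4L^C/X)$. There $H_2\le\Delta^3$ by Lemma~\ref{L:point}, so
$a_2\ne0$. Then \eqref{HH} and \eqref{vino} give
$S_1(\lambda_1\alpha)\ll X^{4/5}L^4$, and this part contributes
$O(X^{\rho-6/5+\eps})$.

\smallskip\noindent\textbf{Case (ii).}
Let $\delta=(2-k)/(8k)$. By \eqref{fejer1} we have
$\int_I|S_k(\lambda_4\alpha)|^2\dx\alpha\ll X^{1/k}L^2$. So, by H\"older's
inequality and \eqref{hua}, the points where
$|S_2(\lambda_i\alpha)|\le X^{1/4+\delta}$ for $i=1$ or $i=2$ contribute
\[
  \ll X^{1/4+\delta}X^{1/2}X^{1/(2k)}L^C=X^{\rho-1-\delta}L^C.
\]
Let $\n$ be the rest of $I\cap\m$. By Cauchy's inequality and
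Lemma~\ref{L:div} with $s=1$, it is enough to prove that
\begin{equation}\label{22}
  \int_\n|S_2(\lambda_1\alpha)S_2(\lambda_2\alpha)|^2\dx\alpha
  \ll XL^C\Delta^{-1/2}.
\end{equation}
Where $\lambda_1\alpha$ or $\lambda_2\alpha$ lies in $\E$, this follows from
\eqref{key} and \eqref{hua}. Elsewhere \eqref{key} shows that
$H_1,H_2\le X^{1/2-\delta}$ and that the integrand is
$O(X^{2+\eps}/(H_1H_2))$. In particular, the last bound in \eqref{mrel} is
$o(1)$.

If $a_2=0$, it follows that $a_1=0$, and so $H_1\asymp H_2\asymp X|\alpha|$.
Such points with $|\alpha|>X^{\sigma-1}$ contribute $O(X^{1-\sigma+\eps})$.
For $B/X<|\alpha|\le X^{\sigma-1}$ the integrand is $O(L^C\alpha^{-2})$ by
Lemma~\ref{L:point}, and the contribution is $O(XL^C/B)$.

Now let $a_2\ne0$. We restrict to $Z_i/2<H_i\le Z_i$ and put $Z=Z_1Z_2$, so
that $q_0/\Delta\ll Z\ll X^{1-2\delta}$. By \eqref{best}, as $m$ runs over
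$q_0$ consecutive integers, the points $\theta m$ are $1/(2q_0)$-spaced
modulo $1$. So the number $N_1$ of values $m\ne0$ allowed by \eqref{mrel}
satisfies
\[
  N_1\ll\frac{\Delta Z}{q_0}\Bigl(\frac{q_0Z}{X}+1\Bigr)
  \ll\Delta ZX^{-2\delta}.
\]
Each $m$ determines the non-zero integer $q_2a_1$, and therefore arises from
$O(X^\eps)$ quadruples $(a_1,q_1,a_2,q_2)$. Each quadruple confines $\alpha$
to a set of measure
\[
  \ll X^{-1}\min(Z_1/q_1,Z_2/q_2)\ll X^{-1}(\Delta Z/|m|)^{1/2}.
\]
The total measure is thus
$\ll X^{\eps-1}(\Delta ZN_1)^{1/2}\ll ZX^{-1-\delta+\eps}$, and the
contribution to \eqref{22} is $O(X^{1-\delta+\eps})$. There are $O(L^2)$
pairs $(Z_1,Z_2)$, so \eqref{22} and \eqref{inter} follow.

\subsection{The trivial arc}

We have $\int_I|\mathcal{S}|\ll X^{\rho-1}L^C$ for every $I$. This follows
from Cauchy's inequality, using Lemma~\ref{L:minor} with $\Delta=1$ in case
(i), and Lemma~\ref{L:div} with \eqref{hua} in case (ii). The trivial arc
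therefore contributes $O(X^{\rho-1}L^C/\Delta)=o(\eta^2X^{\rho-1})$. This
proves \eqref{goal} and Theorem~\ref{T2}. \qed

\section{$L^4$-norms of exponential sums over squares}\label{sec:L4}

It remains to prove \eqref{key}. The only earlier estimates that we use are
Weyl's inequality \eqref{weyl} and $H(\alpha)\le2X^{1/2}$. For a function $f$
supported on $[P]=\{1,\dots,P\}$, the Gowers norm is defined by
\[
  \|f\|_{U^3[P]}^8=\frac{\mathcal{U}(f)}{\mathcal{U}(\mathbf{1}_{[P]})},
  \qquad
  \mathcal{U}(f)=\sum_{h,h'\in\Z}\Bigl|\sum_{x\in\Z}
  f(x)\overline{f(x+h)f(x+h')}f(x+h+h')\Bigr|^2.
\]
We first show that this norm controls the part of the fourth moment which
comes from values somewhat above the square-root size.

\begin{Theorem}\label{T3}
Let $Q\le P$ be a product of $\omega\ge1$ distinct primes congruent to $3$
modulo $4$. Let $f$ be supported on the elements of $[P]$ coprime to $Q$,
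with $|f|\le1$, and put $F(\alpha)=\sum_xf(x)e(\alpha x^2)$. Then
\[
  \int_{\substack{0\le\alpha\le1\\|F(\alpha)|^2\ge2QP}}|F(\alpha)|^4\dx\alpha
  \ll P^2(\log P)^4\bigl(2^{-\omega}+Q^4\|f\|_{U^3[P]}\bigr)^{1/2},
\]
with an absolute implicit constant.
\end{Theorem}

\begin{Theorem}\label{T4}
There is an absolute constant $c_0\in(0,1/30)$ with the following property.
For every large $X$ there is a measurable set $\E\subset\R$ of period $1$
such that
\[
  \int_{\E\cap[0,1]}|S_2(\alpha)|^4\dx\alpha\ll X\exp(-L^{c_0}),
\]
and $S_2(\alpha)\ll_\eps X^{1/2+\eps}H(\alpha)^{-1/2}$ for all
$\alpha\notin\E$ and $\eps>0$.
\end{Theorem}

\subsection{Proof of Theorem \ref{T3}}

Put
\[
  r(n)=\sum_{x^2-y^2=Qn}f(x)\overline{f(y)}.
\]
The theorem follows on combining the next two lemmas.

\begin{Lemma}\label{L:amp}
The integral in Theorem~\ref{T3} is
$\ll4^{-\omega}Q\log P\sum_{n\ge1}|r(n)|^2$.
\end{Lemma}

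\begin{Lemma}\label{L:vN}
We have
\[
  \sum_{n\ge1}|r(n)|^2\ll\frac{4^\omega P^2(\log P)^3}{Q}
  \bigl(2^{-\omega}+Q^4\|f\|_{U^3[P]}\bigr)^{1/2}.
\]
\end{Lemma}

\begin{proof}[Proof of Lemma \ref{L:amp}]
Let $b$ and $b'$ run over the squares of units modulo $Q$. Set
\[
  F_b(\alpha)=\sum_{x^2\equiv b\ (\mathrm{mod}\ Q)}f(x)e(\alpha x^2),
  \qquad
  \Phi(\alpha)=\sum_b|F_b(\alpha)|^2=\sum_{n\in\Z}r(n)e(Qn\alpha).
\]
Let $p\mid Q$. Since $p\equiv3\pmod4$, the congruence
$x^2+y^2\equiv t\pmod p$ has $p+1$ solutions if $p\nmid t$, and no solution
in units if $p\mid t$. Hence, for every $t$, the number of pairs $(b,b')$
with $b+b'\equiv t\pmod Q$ is at most
\[
  N_Q=\prod_{p\mid Q}\frac{p+1}4\ll4^{-\omega}Q\log P.
\]
We have $F(\alpha+a/Q)=\sum_bF_b(\alpha)e(ab/Q)$. By orthogonality and
Cauchy's inequality,
\begin{equation}\label{local}
  \frac1Q\sum_{a=1}^Q\Bigl|F\Bigl(\alpha+\frac aQ\Bigr)\Bigr|^4
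  =\sum_{t=1}^Q\Bigl|\sum_{b+b'\equiv t}F_b(\alpha)F_{b'}(\alpha)\Bigr|^2
  \le N_Q\Phi(\alpha)^2.
\end{equation}
Since $|F|^2\le Q\Phi$, the range of integration lies in
$\Omega=\{\alpha\in\R/\Z:\Phi(\alpha)\ge2P\}$. This set is invariant under
translation by $1/Q$. On it $\Phi\le2(\Phi-r(0))$, because $r(0)\le P$. By
\eqref{local} and Parseval's identity,
\[
  \int_\Omega|F|^4\le N_Q\int_\Omega\Phi^2
  \le4N_Q\int_0^1(\Phi-r(0))^2=8N_Q\sum_{n\ge1}|r(n)|^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:vN}]
Write $d^*=Q/d$ for $d\mid Q$, and let $f$ vanish at non-integers. Suppose
that $x^2-y^2=Qn>0$, with $x$ and $y$ in the support of $f$. Each prime
factor of $Q$ divides exactly one of $x-y$ and $x+y$. So there is a unique
$d\mid Q$ such that $x-y=du$ and $x+y=d^*v$ with integers $u,v\ge1$. Thus
\[
  r(n)=\sum_{\substack{uv=n\\u,v\ge1}}R(u,v),
  \qquad
  R(u,v)=\sum_{d\mid Q}f\Bigl(\frac{d^*v+du}2\Bigr)
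  \overline{f\Bigl(\frac{d^*v-du}2\Bigr)}.
\]
The term indexed by $d$ vanishes unless $|u|\le P/d$ and $1\le v\le2P/d^*$.
Two applications of Cauchy's inequality give
\[
  \sum_{n\ge1}|r(n)|^2
  \le\sum_{u,v\ge1}\tau(uv)|R(u,v)|^2\le(\Sigma_1\Sigma_2)^{1/2},
\]
where $\Sigma_2=\sum_{u,v\in\Z}|R(u,v)|^2$ and
\[
  \Sigma_1=\sum_{u,v\ge1}\tau(uv)^2|R(u,v)|^2
  \le2^\omega\sum_{d\mid Q}\sum_{u\le P/d}\tau(u)^2\sum_{v\le2P/d^*}\tau(v)^2
  \ll\frac{4^\omega P^2(\log P)^6}{Q}.
\]
It therefore suffices to show that
\begin{equation}\label{sigma2}
  \Sigma_2\ll2^\omega P^2/Q+4^\omega Q^3P^2\|f\|_{U^3[P]}.
\end{equation}

We expand the square into a sum over pairs $d_1,d_2\mid Q$. The pairs with
$d_1=d_2$ give the first term. For $d_1\ne d_2$ we must sum
$f(x_1)\overline{f(y_1)f(x_2)}f(y_2)$ over the quadruples in $[P]^4$ of the
form
\begin{equation}\label{forms}
  x_i=\tfrac12(d_i^*v+d_iu),\qquad y_i=\tfrac12(d_i^*v-d_iu)\qquad(i=1,2)
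\end{equation}
with $u,v\in\Z$. These are exactly the quadruples with $d_1\mid x_1-y_1$,
$d_1^*\mid x_1+y_1$ and
\begin{equation}\label{system}
  d_2(x_1-y_1)=d_1(x_2-y_2),\qquad d_2^*(x_1+y_1)=d_1^*(x_2+y_2).
\end{equation}
The two divisibility conditions hold for exactly $Q$ pairs of classes
$(x_1,y_1)$ modulo $Q$. We fix one pair, and absorb the indicator functions
of the two classes into the factors $f(x_1)$ and $\overline{f(y_1)}$.

Choose a prime $M$ with $2QP<M\le4QP$, and regard $[P]$ as a subset of
$\F_M$. On $[P]^4$ the equations \eqref{system} are equivalent to the
corresponding congruences modulo $M$. The solutions of these congruences are
parametrized by \eqref{forms}, with $(u,v)\in\F_M^2$. The four linear forms
are pairwise non-proportional over $\F_M$, because $2Q$ and
$d_1^*d_2\pm d_2^*d_1$ are non-zero and at most $2Q^2<M$ in absolute value.

For such forms $\psi_1,\dots,\psi_4$ and functions $|g_j|\le1$, the
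generalized von Neumann inequality (see \cite{GT}) states that
\[
  \Bigl|\sum_{u,v\in\F_M}\prod_{j=1}^4g_j(\psi_j(u,v))\Bigr|
  \le M^2\|g_4\|_{U^3(\F_M)}.
\]
(One translates $(u,v)$ along the kernels of $\psi_1,\psi_2,\psi_3$ and
applies Cauchy's inequality three times.) Here $g_4=f$, and
$\|f\|_{U^3(\F_M)}^8=M^{-4}\mathcal{U}(f)\le\|f\|_{U^3[P]}^8$. So each pair
$d_1\ne d_2$ contributes at most $16Q^3P^2\|f\|_{U^3[P]}$, which proves
\eqref{sigma2}.
\end{proof}

\subsection{Proof of Theorem \ref{T4}}

Let $P=\lfloor X^{1/2}\rfloor$, $w=\exp((\log P)^{1/10})$ and
$W=\prod_{p\le w}p$. We need the following unconditional result, in which
$\chi$ and $\beta$ account for a possible Siegel zero.

\begin{Lemma}[Leng \cite{Leng}; see Proposition 4.6 of \cite{MTW}]
\label{L:leng}
There is an absolute constant $\kappa\in(0,1/10)$ with the following
property. For every large $P$ there are $\beta\in(0,1]$ and a function
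$\chi$, which is either zero or a real primitive character of conductor at
most $w$, such that
\[
  \widetilde\Lambda(x)=\frac{W}{\varphi(W)}\mathbf{1}_{(x,W)=1}
  \bigl(1-\chi(x)x^{\beta-1}\bigr)
\]
satisfies
$\|(\Lambda-\widetilde\Lambda)\mathbf{1}_{[P]}\|_{U^3[P]}
\ll\exp(-(\log P)^\kappa)$.
\end{Lemma}

Let $Q$ be the product of the primes $p\le L^{\kappa/2}$ with
$p\equiv3\pmod4$. Then $Q\mid W$, $\log Q\ll L^{\kappa/2}$ and
$\omega\gg L^{\kappa/2}/\log L$. For $x\in[P]$ put
\[
  f(x)=L^{-1}\bigl(\Lambda(x)-\widetilde\Lambda(x)\bigr)\mathbf{1}_{(x,Q)=1},
\]
so that $|f|\le1$. The last factor affects only $O(L^2)$ values of $x$, and
so it changes the $U^3[P]$-norm by $O((L^2/P)^{1/8})$. Put $V=(2QP)^{1/2}$
and $c_0=\kappa/3$. Theorem~\ref{T3} and Lemma~\ref{L:leng} yield
\begin{equation}\label{Fsmall}
  L^4\int_0^1|F(\alpha)|^4\mathbf{1}_{|F(\alpha)|\ge V}\dx\alpha
  \ll X\exp(-L^{c_0}).
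\end{equation}

Now let $D=\exp(L^{1/2})$ and insert
$\mathbf{1}_{(x,W)=1}=\sum_{d\mid(x,W)}\mu(d)$, where $\mu$ is the M\"obius
function. This gives $\widetilde\Lambda=\Lambda_1+\Lambda_2$, where
$\Lambda_1$ collects the terms with $d\le D$ and $\Lambda_2$ the others. Put
$E_j(\alpha)=\sum_{x\le P}\Lambda_j(x)e(\alpha x^2)$. Then
\begin{equation}\label{decomp}
  S_2=LF+E_1+E_2+O(P^{1/2}).
\end{equation}

\smallskip\noindent\textbf{Estimation of $E_1$.}
For $d\le D$, the functions $\mathbf{1}_{d\mid x}$ and
$\mathbf{1}_{d\mid x}\chi(x)$ have period at most $Dw$. Each is thus a
combination of at most $Dw$ additive characters, with coefficients bounded by
$1$. We remove the monotone factor $x^{\beta-1}$ by partial summation and
apply \eqref{weyl}. As $LD^2w\ll X^\eps$, we obtain
\begin{equation}\label{E1}
  E_1(\alpha)\ll X^{1/2+\eps}H(\alpha)^{-1/2}.
\end{equation}

\smallskip\noindent\textbf{Estimation of $E_2$.}
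We have $|\Lambda_2(x)|\le L\tau(x)$. By Rankin's trick, the number of
$x\le P$ with $\Lambda_2(x)\ne0$ is at most
\[
  P\sum_{d\mid W,\ d>D}\frac1d
  \le PD^{-1/\log w}\prod_{p\le w}\Bigl(1+\frac3p\Bigr)
  \ll PL\exp(-L^{2/5}).
\]
By Cauchy's inequality,
$\sum_{x\le P}\Lambda_2(x)^4\ll PL^C\exp(-L^{2/5}/2)$. An integer $n$ is a
sum of two positive squares in at most $\tau(n)$ ways. So, by Cauchy's
inequality again,
\begin{align}
  \int_0^1|E_2|^4
  &\le\sum_{x,y\le P}\tau(x^2+y^2)\Lambda_2(x)^2\Lambda_2(y)^2\notag\\
  &\le\Bigl(\sum_{n\le2X}\tau(n)^3\Bigr)^{1/2}\sum_{x\le P}\Lambda_2(x)^4
  \ll X\exp(-L^{1/3}).\label{E2}
\end{align}

\smallskip
For large $X$, \eqref{decomp} implies that
\[
  |S_2|\le|E_1|+2LV+|E_2|+L|F|\mathbf{1}_{|F|\ge V}.
\]
We define $\E=\{\alpha:|S_2(\alpha)|>2|E_1(\alpha)|+4LV\}$. On $\E$ we have
$|S_2|\le2|E_2|+2L|F|\mathbf{1}_{|F|\ge V}$, so the first assertion follows
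from \eqref{Fsmall} and \eqref{E2}. The second follows from \eqref{E1},
because $LV\ll X^{1/4+\eps}$ and $H(\alpha)\le2X^{1/2}$. \qed

\end{document}
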